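\documentclass{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\sech}{sech}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} (\emph{#2})}

\begin{document}

\title[Klein-Gordon Breathers]{Nonexistence of Breathers for the 1D $\phi^4$ and Cubic Klein-Gordon Equations Outside a Countable Set of Periods}
\author{Claude}
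\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all but countably many periods in any bounded range, the $\phi^4$ equation on the line has no breathers of small amplitude. There is no assumption on their symmetry, energy, or number of bumps. For the focusing cubic Klein-Gordon equation we exclude antiperiodic breathers of every size, for all but countably many periods below $6\pi$. The proof continues a hypothetical family down to zero amplitude, uses the action to show that it has only one bump, and then finds an obstruction by reduction modulo a prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the existence of time periodic solutions to
\begin{equation}\label{KG}
(\Box+1)u+f(u)=0,\qquad \Box=\partial_t^2-\partial_x^2,
\end{equation}
where $f(u)=\alpha u^2+\beta u^3+O(u^4)$ is a real entire function. We always assume the focusing condition
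\[
\gamma:=\tfrac5{12}\alpha^2-\tfrac38\beta>0 .
\]
A \emph{breather} of period $T$ is a nonzero real solution $u\in C(\R;H^1)\cap C^1(\R;L^2)$ with $u(t+T)=u(t)$. The period need not be minimal. The sine-Gordon equation, for which $f(u)=\sin u-u$, has an explicit breather for every $T>2\pi$, and its energy tends to zero as $T\to2\pi$. The other basic example is the $\phi^4$ model
\begin{equation}\label{phi4}
\Box\phi-2\phi+2\phi^3=0,
\end{equation}
which becomes \eqref{KG} with $f=3u^2+2u^3$ on setting $\phi(t,x)=1+2u(2t,2x)$. Dashen, Hasslacher and Neveu \cite{DHN} found a formal family of small breathers for this model in 1975. Segur and Kruskal \cite{SK} argued, by asymptotics beyond all orders, that no true solutions correspond to it. Our main results are these.

\begin{thm}\label{thm_phi4}
For every $T_0>0$ there is $\delta>0$ with the following property. For all but countably many $T\in(0,T_0]$, the only $T$-periodic finite energy solution of \eqref{phi4} with $\|\phi-1\|_{L^\infty}\leqslant\delta$ is $\phi\equiv1$.
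\end{thm}

\begin{thm}\label{thm_cubic}
For all but countably many $T\in(0,6\pi)$, the equation $(\Box+1)u=u^3$ has no breather, of any size, with $u(t+T/2)=-u(t)$.
\end{thm}

The symmetry in Theorem \ref{thm_cubic} is that of the sine-Gordon breather.

These questions come from stability theory. Small, smooth, compactly supported data for \eqref{KG} give decaying solutions, by work of Delort \cite{D} (see also \cite{LS}). Sterbenz \cite{St} extended the decay estimate to variable cubic coefficients, as a model for the asymptotic stability of the $\phi^4$ and sine-Gordon kinks. These theorems need spatial localization. In the energy space, breathers are the first obstruction to decay. Asymptotic stability of the $\phi^4$ kink is known there for odd perturbations \cite{KMM1}, and for odd $f$ the same parity rules out small breathers \cite{KMM2}. The recent theorem without parity in \cite{CLY} assumes that there is no threshold resonance, which excludes the $\phi^4$ model.

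Several rigorous results restrict breathers. Coron \cite{Co} showed that nonstatic ones have $T\geqslant2\pi$. Denzler \cite{De1,De2} and Birnir, McKean and Weinstein \cite{BMW} proved that the sine-Gordon family does not persist under nontrivial perturbations. Kichenassamy \cite{Ki} characterized the sine-Gordon equation under hypotheses on continuation to complex time. The closest work to ours is that of Gomide, Guardia, Seara and Zeng \cite{GGSZ}. They exclude small \emph{single-bump} breathers for odd analytic $f$ when a certain Stokes constant is nonzero, which they show is generic. For \eqref{phi4}, Kowalczyk and Martel \cite{KM2}, following \cite{KM1}, proved that small energy breathers of bounded period, with amplitude not small compared to their energy, are close to finite sums of bumps. They leave existence open.

Excluding one bump does not exclude several. The radiation emitted by different bumps can cancel, and for ODE this does produce multi-bump homoclinic orbits at special parameter values \cite{MHO,CA}. Our first task is to show that such cancellation cannot persist over an interval of periods. The second is to find an obstruction that can be checked for a given $f$, without computing a Stokes constant.

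To describe the obstruction, let $F=\sum c_{jk}(\nu)z^jw^k=z+w+\cdots$ be the formal series determined by
\begin{equation}\label{recursion}
L_{jk}\,c_{jk}=[z^jw^k]f(F),\qquad L_{jk}=(j-k)^2-1+\nu jk,\qquad j+k\geqslant2 .
\end{equation}
Each $c_{jk}$ is a rational function of $\nu$. This is the expansion of a breather in decreasing exponentials, of the kind studied in \cite{Ki}. Call $f$ \emph{resonant} if for every $r>0$ some $c_{jk}$ has a pole in $(-r,0)$. Let $W(u)=\frac12u^2+\int_0^uf$. Theorems \ref{thm_phi4} and \ref{thm_cubic} follow from the next two statements.

\begin{thm}\label{thm_gen}
Let $f$ be resonant.
\begin{enumerate}
\item[(I)] For every $T_0$ there is $\delta>0$ such that breathers with $\|u\|_{L^\infty}\leqslant\delta$ exist for at most countably many periods $T\leqslant T_0$.
\item[(II)] Suppose in addition that
\begin{equation}\label{sign}
f\text{ is odd, and }\ 2W(u)-uW'(u)\geqslant cu^4\ \text{ on }\R\text{ for some }c>0 .
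\end{equation}
Then breathers with $u(t+T/2)=-u(t)$ exist for at most countably many $T<6\pi$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm_res}
The nonlinearities $3u^2+2u^3$ and $-u^3$ are resonant. So is every polynomial $\sum_{n=2}^dg_nu^n$ with $d\geqslant3$, and every polynomial $\sum_{n=1}^dg_nu^{2n+1}$, whose coefficients are algebraically independent over $\mathbb{Q}$.
\end{thm}

We do not prove that the exceptional sets of periods are empty. In particular our results do not contain those of \cite{GGSZ}, and they do not settle asymptotic stability of the $\phi^4$ vacuum or kink.

We treat $x$ as the evolution variable, as in \cite{W,GGSZ}. The reduction to one dominant harmonic and the decomposition into bumps have counterparts in \cite{GGSZ,KM1,KM2}, and the small amplitude expansion is classical \cite{DHN,SK,Ki}. Number theoretic arguments were used for a different breather problem in \cite{De2}. To our knowledge the action argument of Section \ref{main_sect} and the congruence of Section \ref{res_sect} are new.

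Section \ref{eq_sect} introduces coordinates and outlines the proof. Section \ref{norm_sect} contains uniqueness and a-priori bounds. In Section \ref{main_sect} we state four propositions and deduce Theorem \ref{thm_gen}. They are proved in Sections \ref{pulse_sect} and \ref{chain_sect}. Section \ref{res_sect}, which can be read independently, proves Theorem \ref{thm_res}.

\subsection{Basic Notation}
We write $a\lesssim b$ for $a\leqslant Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. For functions on $\mathbb{T}=\R/2\pi\mathbb{Z}$, $\av{g}$ is the mean and $\|g\|=\av{|g|^2}^{1/2}$. For even $g$ we write $g=\sum_{n\geqslant0}g_n\cos n\theta$ and $g^\perp=g-g_1\cos\theta$. A prime on a function of $y$ means $\partial_y$, and a dot means $\partial_\e$. The pairing on $\mathbb{T}\times\R$ is $(g,h)=\int\av{gh}\,dy$. Finally,
\[
Q(X)=\gamma^{-\frac12}\sech X,\qquad \varphi(\theta)=\alpha\big(\tfrac16\cos2\theta-\tfrac12\big).
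\]

\section{Equations and Coordinates}\label{eq_sect}

Set $\mu=(T/2\pi)^2$ and $(\theta,y)=\mu^{-1/2}(t,x)\in\mathbb{T}\times\R$. Then \eqref{KG} becomes
\begin{equation}\label{eq}
\cE(u):=-u''-K^2u+\mu f(u)=0,\qquad K^2=-\partial_\theta^2-\mu .
\end{equation}
This is a locally well posed evolution in $y$ for $\bu=(u,u')\in\cH=H^1(\mathbb{T})\times L^2(\mathbb{T})$. We write $\|\bu\|$ for the norm in $\cH$. A breather lies in $H^1\cap L^\infty(\mathbb{T}\times\R)$, so the linear energy estimate on unit intervals gives $\bu\in C_0\cap L^2(\R;\cH)$. From now on a breather means a nonzero real solution in this class.

The Hamiltonian of \eqref{eq} is conserved and vanishes at infinity. This gives the \emph{pressure identity}
\begin{equation}\label{pressure}
\av{u'^2+u_\theta^2}=2\mu\av{W(u)} .
\end{equation}
The operator $\cE$ is the gradient of the action $\cS(u)=\int\av{\frac12u'^2-\frac12u_\theta^2+\mu W(u)}dy$. For a breather, \eqref{pressure} and $(\cE(u),u)=0$ give
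\begin{equation}\label{action}
\cS(u)=\int\av{u'^2}\,dy=\frac\mu2\int\av{2W(u)-uW'(u)}\,dy .
\end{equation}
Under \eqref{sign}, integration of $\frac{d}{du}(W/u^2)$ shows that $2W\leqslant u^2-cu^4$. In that case
\begin{equation}\label{pressure2}
\av{u'^2+uK^2u+c\mu u^4}\leqslant0 .
\end{equation}

\begin{defn}[Admissible breathers]
Fix small constants $0<\e_0\ll\delta_0\ll1$ depending on $f$, and let $\mu=1+\e^2$ with $\e>0$. A breather is \emph{admissible of type I} if $\e<\e_0$ and $\|u\|_{L^\infty}<\delta_0$. It is \emph{admissible of type II} if \eqref{sign} holds, $\mu<9$, and $u$ has only odd harmonics in $\theta$.
\end{defn}

For type II, solutions of \eqref{eq} and of its linearizations are understood to have only odd harmonics. We shall reduce Theorem \ref{thm_gen} to:

\begin{thm}\label{thm_red}
If $f$ is resonant, admissible breathers of either type exist for at most countably many $\e$.
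\end{thm}

\subsection{Heuristic overview of the proof}
This subsection is only a guide. There is at most one admissible breather for each $\e$, and existence is locally an analytic condition. So uncountably many breathers produce a branch, which we follow as $\e$ decreases. At its lower end the breather separates into $N$ copies of one pulse. The pulse solves the equation except for a jump $-2\sigma(\e)$ in its derivative, and $\sigma$ measures the radiation it emits. This tends to zero at the end of the branch.

Suppose $N\geqslant2$. By \eqref{pressure}, the radiation between two pulses must balance the attraction of their tails. Thus the gap $\ell$ obeys $e^{-\e\ell}\sim\|\sigma\|^2$, up to powers of $\e$, and it must grow. But cancellation of the radiation at infinity fixes the relative phases of the emitted waves, and so locks the gaps. We turn this conflict into a contradiction without tracking any phases, by computing the action and its derivative in $\e$ separately.

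So $N=1$, the branch reaches $\e=0$, and the small pulse has $\sigma\equiv0$. On a ray in the complex $y$-plane the equation is elliptic, and there we continue the pulse to imaginary $\e$. Its expansion at infinity is still given by \eqref{recursion}, with $\nu=4\e^2/\mu$ now negative. Hence the $c_{jk}$ have no small negative poles.

\subsection{Preliminary estimates at spatial infinity}
Put $\lambda_n=\sqrt{\mu-n^2}$. We call the harmonic $n$ hyperbolic if $n^2<\mu$ and oscillatory if $n^2>\mu$. In the next lemma we may allow all harmonics or only odd ones, and we assume $n^2\neq\mu$ for those allowed. Let $\kappa$ be the least hyperbolic exponent $\lambda_n$.

\begin{lem}[Tails]\label{tail_lem}
\begin{enumerate}
\item[(a)] There is $\eta>0$ such that if a breather obeys $\|\bu\|\leqslant\eta$ on an interval $J$, then $\|\bu(y)\|\lesssim e^{-\kappa\operatorname{dist}(y,\partial J)}$ on $J$. The constants are locally uniform in $\mu$.
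\item[(b)] Let $v''+K^2v=Vv$, where $\|V\|_{L^\infty_\theta}$ and $\|\bv\|$ decay exponentially as $y\to-\infty$. If $v\neq0$, then for some hyperbolic $n$ we have $\bv=O(e^{\lambda_ny})$, and $e^{-\lambda_ny}v$ tends to a nonzero combination of $\cos n\theta$ and $\sin n\theta$.
\item[(c)] Let $v''+K^2v=Vv$ on $\R$, with $e^{-ay}\bv$ bounded. Suppose $\mu\leqslant\mu_0$, $a\geqslant c>0$, and $|a-\lambda_n|\geqslant c$ for all hyperbolic $n$. If $\|V\|_{L^\infty}$ is small in terms of $c$ and $\mu_0$, then $v=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{pressure}, the hyperbolic part of $\bu$ controls the oscillatory part when $\eta$ is small. Variation of constants for the hyperbolic part then gives, with $d(y)=\operatorname{dist}(y,\partial J)$,
\[
\|\bu(y)\|\lesssim\eta e^{-\kappa d(y)}+\int_Je^{-\kappa|y-s|}\|\bu(s)\|^2ds .
\]
For bounded $J$, take the supremum against $e^{3\kappa d/4}$, absorb the integral, and insert the resulting bound once more. Unbounded $J$ follow by exhaustion.

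(b) Suppose $V=O(e^{cy})$ and $\bv=O(e^{ay})$. Let $a<a'<a+c$, with $a'$ different from all $\lambda_n$. Variation of constants writes $v$ as a sum of free solutions with exponents $\lambda_n\in[a,a')$, plus $O(e^{a'y})$. Iterate. If no free solution ever appears, the rate eventually exceeds every hyperbolic exponent, and Gronwall's inequality from $-\infty$ gives $v=0$.

(c) Invert $\partial_y^2+K^2$ with the kernel $-e^{-\lambda_n|y|}/2\lambda_n$ on hyperbolic harmonics with $\lambda_n>a$, and by integration from $-\infty$ on the others. This inverse is bounded on $e^{ay}L^\infty(L^2)$ in terms of $c$ and $\mu_0$, and that space contains no nonzero free solution. So $Vv$ can be absorbed.
\end{proof}

\begin{proof}[Proof that Theorem \ref{thm_red} implies Theorem \ref{thm_gen}]
In part (II), \eqref{pressure2} forces $\mu>1$, so the breather is admissible.

In part (I) we discard the periods for which $\mu$ is the square of an integer. If $\mu<\frac14$ we replace $T$ by a multiple for which $\frac14\leqslant\mu<1$. By Lemma \ref{tail_lem}(a), $\bu=O(e^{\kappa y})$. If $\kappa\geqslant\e_0$, then (c) with $a=\e_0/2$ and $V=\mu f(u)/u$ gives $u=0$ for small $\delta$. Hence $\kappa=\lambda_k<\e_0$ for some $k\geqslant1$, and all other hyperbolic exponents exceed $1$. By (b), the difference $u(\theta+2\pi/k,y)-u(\theta,y)$ is $O(e^y)$. By (c) with $a=\frac12$ it vanishes. So $u$ has period $T/k$, and with that period it is admissible of type I, with $\e=\kappa/k$.
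\end{proof}

\section{Norms and A-Priori Bounds}\label{norm_sect}

The first harmonic varies on the scale $\e^{-1}$. For $v$ even in $\theta$ we therefore also use the norm
\[
\tn{v}=|\e v_1|+|v_1'|+\|\bv^\perp\|,
\]
taken at fixed $y$. We fix one of the two types throughout.

\begin{lem}[Basic properties]\label{basic_lem}
For each $\e$ there is at most one admissible breather up to translations. It has a unique translate $u=u^\e$ which is even in $\theta$ and in $y$ and has $A:=u_1>0$. Uniformly for $\mu$ bounded away from $9$,
\begin{equation}\label{basic}
\|\bu\|\lesssim A\lesssim\e,\qquad \int A^4dy\lesssim\cS(u).
\end{equation}
Every solution of $\psi''+K^2\psi=\mu f'(u)\psi$ which is even in $\theta$, bounded in $\cH$, and exponentially decaying at $-\infty$ is a multiple of $u'$.
\end{lem}

\begin{lem}[Small breathers]\label{small_lem}
Let $u=u^\e$ be of type I, and put $M=\int A^2dy$. Then
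\begin{gather}
|A'|+\|\bu^\perp\|\lesssim\e A,\qquad \|u-A\cos\theta-A^2\varphi\|_{L^\infty}\lesssim\e^3+\e^2M,\label{small1}\\
A''=\e^2A-2\gamma A^3+O\big((\e^3+\e^2M)A\big),\qquad A'^2=\e^2A^2-\gamma A^4+O(\e^5+\e^4M^2),\label{small2}\\
\e^2M\lesssim\cS(u)\leqslant\big(\tfrac23+C\e\big)\e^2\int\av{W(u)}\,dy.\label{small3}
\end{gather}
\end{lem}

\begin{proof}[Proof of Lemmas \ref{basic_lem} and \ref{small_lem}]
\step{1}{Uniqueness}
Consider a breather, a difference of two breathers, or a solution $\psi$ as in the statement. Each solves a linear equation as in Lemma \ref{tail_lem}(b), and it vanishes if its coefficient of $e^{\e y}$ at $-\infty$ vanishes. For type II this is because there is no other hyperbolic exponent. For type I it follows from (c) with $a=\frac12$.

After translation, then, $u\sim e^{\e y}\cos\theta$ at $-\infty$, and this determines $u$. In particular $u$ is even in $\theta$. Duhamel's formula from $-\infty$, with source $f(u)\in L^1(H^1)$, shows that $\bu$ is bounded and $O(e^{\e y})$ in $H^2\times H^1$. So $u'$ is one of the solutions $\psi$, and it spans them. Once we know that $A$ never vanishes, $u(\theta,-y)$ must be a $y$-translate of $u$, which gives evenness about some point.

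For type II, \eqref{pressure2} reads $\av{u'^2+u^\perp K^2u^\perp+c\mu u^4}\leqslant\frac12\e^2A^2$. Together with \eqref{action} this gives $A\neq0$ and \eqref{basic}. From now on $u$ is of type I, so $\|\bu\|\lesssim\delta_0$ by \eqref{pressure}.

\step{2}{The first harmonic dominates}
Write $u=u_0+A\cos\theta+r$, and set
\[
\rho^2=\tfrac1{100}A^2+A'^2+\|r'\|^2+\|Kr\|^2,\qquad m(y)=\sup_se^{-|y-s|/4}\|\bu(s)\| .
\]
The equation gives
\begin{equation}\label{zero_mode}
|\rho'|\leqslant\tfrac18\rho+C\|\bu\|^2,\qquad u_0=-\tfrac12\sqrt\mu\,e^{-\sqrt\mu|\cdot|}*\av{f(u)} .
\end{equation}
It follows that $m\lesssim\rho+\delta_0m$ and $|u_0|+|u_0'|\lesssim m^2$. In particular $m\lesssim\rho$. The pressure identity is
\begin{equation}\label{pressure3}
\tfrac12(A'^2-\e^2A^2)+u_0'^2-\mu u_0^2+\|r'\|^2+\|Kr\|^2=\mu\av{2W(u)-u^2}.
\end{equation}
Hence $\rho^2\lesssim A^2+\rho^3$, and so $m\lesssim|A|$. Thus $A>0$ and $\|\bu(s)\|\lesssim e^{|s-y|/4}A(y)$.

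\step{3}{The amplitude}
Let $a=\e+\sup A$. Since $\av{\cos^3\theta}=0$, the right side of \eqref{pressure3} is $O(A^2\|Kr\|+A^4)$. Therefore $|A'|+\|\bu^\perp\|\lesssim aA$. Now $\av{f(u)}=\frac\alpha2A^2+O(aA^2)$ has derivative $O(aA^2)$, so \eqref{zero_mode} gives $u_0=-\frac\alpha2A^2+O(aA^2)$ and $u_0'=O(aA^2)$. Define
\[
\td r=r-c_2A^2\cos2\theta-c_3A^3\cos3\theta,\qquad c_2=\frac{\mu\alpha}{2(4-\mu)},\qquad c_3=\frac{\mu(\alpha c_2+\beta/4)}{9-\mu}.
\]
The right side of \eqref{pressure3} equals $\mu(\alpha A^2u_0+\frac\alpha2A^2r_2+\frac3{16}\beta A^4)+O(a^3A^2)$. Completing the square in $r_2$ yields
\begin{equation}\label{pressure4}
A'^2-\e^2A^2+\gamma A^4+2\|\td r'\|^2+2\|K\td r\|^2=O(a^3A^2).
\end{equation}
At the maximum of $A$ we get $\gamma(\sup A)^2\leqslant\e^2+Ca^3$, so $a\lesssim\e$. The constant does not depend on $\delta_0$. In particular $\|u\|_{L^\infty}\leqslant\delta_0/2$.

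\step{4}{The radiation}
Projection of \eqref{eq} now gives, with $\Pi$ the projection on harmonics $n\geqslant2$,
\begin{align}
A''&=\e^2A-2\gamma A^3+\mu\alpha A\td r_2+O(\e^2A^2),\label{A_eq}\\
\td r''+K^2\td r&=2\mu\alpha A\,\Pi(\td r\cos\theta)+O_{L^2}(\e^2A^2).\label{r_eq}
\end{align}
Let $E=\|\td r'\|^2+\|K\td r\|^2-2\mu\alpha A\av{\td r^2\cos\theta}$. Then $\sqrt E\approx\|\td{\mathbf r}\|\lesssim\e A$, and
\[
|E'|\lesssim|A'|E+\e^2A^2\sqrt E\lesssim\e^2A^2\sqrt E .
\]
So $\|\td{\mathbf r}\|\lesssim\e^2M$. This proves \eqref{small1} and \eqref{small2}.

\step{5}{The action}
By \eqref{r_eq}, $(4-\mu)\td r_2=-\td r_2''+O(\e A^2)$. An integration by parts gives $\int A^2\td r_2=O(\e^3M)$. Also
\[
\av{2W(u)-uW'(u)}=\tfrac\gamma2A^4-\tfrac\alpha4A^2\td r_2+O(\e^3A^2).
\]
So \eqref{action} gives $\cS=\frac\gamma4\int A^4+O(\e^3M)$. Multiplying \eqref{A_eq} by $A$ and integrating shows that $\e^2M\lesssim\int A^4$. Thus $\cS\approx\int A^4\approx\e^2M$. Finally, integration of \eqref{pressure4} and the first formula in \eqref{action} give $2\cS+\gamma\int A^4\leqslant(1+C\e)\e^2M$. That is, $6\cS\leqslant(1+C\e)\e^2M$. Since $\int\av{W(u)}=(\frac14+O(\e))M$, we have \eqref{small3}.
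\end{proof}

\section{Main Constructions and Estimates}\label{main_sect}

All solutions from now on are even in $\theta$. We allow complex $\e$, always with $\mu=1+\e^2$.

\begin{defn}[Pulses]
A \emph{family of pulses} is a family $B=B^\e$ of functions, even in $y$, which solve \eqref{eq} in $\cH$ for $y\leqslant0$. We require that it is holomorphic in $\e$, real for real $\e$, and that uniformly for $y\leqslant0$
\begin{equation}\label{pulse}
\tn{B-be^{\e y}\cos\theta}\lesssim|\e e^{\e y}|^2,\qquad |b(\e)|\approx|\e|,
\end{equation}
with $b>0$ for real $\e$. Its \emph{defect} is $\sigma(\e)=B'(0^-)\in L^2(\mathbb{T})$. Thus $\cE(B)=2\sigma\,\delta_{y=0}$.
\end{defn}

\begin{prop}[Pulses near a breather]\label{near_prop}
Suppose $u^*=u^{\e_*}$ exists. For $\e$ near $\e_*$ there is a family of pulses with $B^{\e_*}=u^*$ and the following properties.
\begin{enumerate}
\item[(a)] If $\e$ is close to $\e_*$ and $\bu^\e$ is close to $\bu^*$ in $L^\infty(\R;\cH)$, then $u^\e=B^\e$.
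\item[(b)] The defect is orthogonal to $\psi'(0)$ for every exponentially decaying solution of $\psi''+K^2\psi=\mu f'(u^*)\psi$ on $y\leqslant0$, with $\e=\e_*$.
\end{enumerate}
\end{prop}

\begin{prop}[Small pulses]\label{small_prop}
For some $\e_1>0$ there is a family of pulses on $\{0<|\e|<\e_1,\ |\arg\e|<\pi/8\}$ such that, for $y\leqslant0$ and every $m$,
\begin{equation}\label{small_pulse}
B=\e Q(\e y)\cos\theta+\e^2Q(\e y)^2\varphi+O(|\e^3e^{\e y}|),\qquad
\|\sigma\|\lesssim_m|\e|^m,\qquad |\sigma_0|+|\sigma_1|\lesssim|\e|\,\|\sigma\| .
\end{equation}
If $\sigma\equiv0$, then $f$ is not resonant.
\end{prop}

Call $\e_*$ \emph{regular} if $u^{\e_*}$ exists and the defect in Proposition \ref{near_prop} vanishes identically. In that case $u^\e=B^\e$ for nearby real $\e$, and by (a) these values are regular too. So the regular set is open. On it $S(\e)=\cS(u^\e)$ is analytic, and by \eqref{pressure}
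\begin{equation}\label{Sdot}
\dot S=2\e\int\av{W(u^\e)}\,dy>0 .
\end{equation}

Now suppose that $(\e_*,\bar\e]$ consists of regular values, where $\e_*\geqslant0$. In the next two propositions, limits are taken as $\e\downarrow\e_*$, estimates hold for $\e$ close to $\e_*$, and constants may depend on the branch.

\begin{prop}[The end of a branch]\label{end_prop}
If $\e_*>0$ then $u^{\e_*}$ exists. Let $B$ be the family of Proposition \ref{near_prop} if $\e_*>0$, and that of Proposition \ref{small_prop} if $\e_*=0$. Then either $\sigma\equiv0$, or there are a fixed $N\geqslant2$ and points $y_1<\dots<y_N$, depending on $\e$, with the following property. Put
\[
U=\sum_jB(\cdot-y_j),\quad v=u^\e-U,\quad \ell_j=y_{j+1}-y_j,\quad \ell=\min_j\ell_j,\quad \tau=e^{-\e\ell/2}.
\]
Then
\begin{equation}\label{chain}
\|\sigma\|\approx\e^2\tau,\qquad \sup_y\|\bv\|\lesssim\|\sigma\|,\qquad \int\|v\|^2dy\lesssim\ell\|\sigma\|^2 .
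\end{equation}
\end{prop}

In both cases the first relation in \eqref{chain} implies
\begin{equation}\label{negl}
\e\ell\to\infty,\qquad \e^{-m}\ell^m\tau\to0\quad\text{for every }m .
\end{equation}

\begin{prop}[The action of a chain]\label{action_prop}
In the second alternative of Proposition \ref{end_prop}, let $D(\e)=S(\e)-N\cS(B^\e)$ and $H=\e b^2\sum_je^{-\e\ell_j}$. Then
\begin{align}
D&=-H+\sum_j\av{\sigma\,v(y_j)}+o(\|\sigma\|^2),\label{D1}\\
\dot D&=-\dot H+2\sum_j\av{\dot\sigma\,v(y_j)}+O(\ell\|\sigma\|^2),\label{D2}
\end{align}
where $\dot H$ is computed with the $\ell_j$ held fixed.
\end{prop}

No continuity of the $y_j$ in $\e$ is claimed or needed.

\begin{proof}[Proof that Propositions \ref{near_prop}--\ref{action_prop} imply Theorem \ref{thm_red}]
\step{1}{Finding a branch}
Suppose $u^\e$ exists for uncountably many $\e$. The space $\R\times C_0(\R;\cH)$ is separable, so one of the pairs $(\bar\e,\bu^{\bar\e})$ is a limit of others. By Proposition \ref{near_prop}(a) its defect has a nonisolated zero, so $\bar\e$ is regular. Let $(\e_*,\bar\e]$ be the largest interval of regular values ending at $\bar\e$.

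The alternative $\sigma\equiv0$ in Proposition \ref{end_prop} cannot hold. If $\e_*>0$ it would make $\e_*$ regular, and if $\e_*=0$ it would contradict resonance. So $N\geqslant2$. Cauchy's estimate gives $\dot b/b=O(\e^{-1})$. By \eqref{chain} and \eqref{negl},
\begin{equation}\label{H}
H\approx\e^{-1}\|\sigma\|^2,\qquad \tfrac34\ell H\leqslant-\dot H\lesssim\ell H .
\end{equation}

\step{2}{The case $\e_*>0$}
Put $s=\e-\e_*$, and let $n\geqslant1$ be the order of the zero of $\sigma$ at $\e_*$. Then $\|\sigma\|\approx s^n$, $s\dot\sigma=n\sigma+O(s^{n+1})$, and $\ell\approx\log(1/s)$. The sums in \eqref{D1} and \eqref{D2} cancel to leading order in the combination
\[
s\dot D-2nD=2nH+o(s^{2n})\gtrsim s^{2n}.
\]
Thus $\frac{d}{ds}(s^{-2n}D)\gtrsim s^{-1}$. But $s^{-2n}D$ is bounded by \eqref{D1}, a contradiction.

\step{3}{The case $\e_*=0$}
Now \eqref{D1} and \eqref{H} give $D=-(1+O(\e))H$. So $\e|D|\approx\|\sigma\|^2>0$, and by \eqref{D2}
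\begin{equation}\label{logD}
\frac{d}{d\e}\log|D|\leqslant-\frac\ell4+C\e\frac{\|\dot\sigma\|}{\|\sigma\|}
\end{equation}
on some interval $(0,\e_2]$. For a large integer $m$, the positive function $\e^{1-2m}|D|$ tends to zero as $\e\to0$, by \eqref{small_pulse}. Let $\e$ be a point where it attains its maximum on $(0,\e_2]$. This point tends to $0$ as $m\to\infty$, so it is interior, and there the left side of \eqref{logD} is $(2m-1)/\e$. Consider
\[
\Psi(\zeta)=(1+\zeta)^{-m}\,\sigma(\e+\e\zeta)/\|\sigma(\e)\|,\qquad|\zeta|\leqslant\tfrac14 .
\]
By maximality, $\|\Psi\|\leqslant C$ for real $\zeta$, with $C$ independent of $m$. By \eqref{chain} and \eqref{negl}, $\|\Psi\|\leqslant e^\Lambda$ on the whole disc, where $\Lambda=C(m+\e\ell)$. The two constants theorem on each half disc gives $\log\|\Psi\|\leqslant C+C\Lambda|\operatorname{Im}\zeta|$ for $|\zeta|\leqslant\frac18$. Cauchy's estimate on $|\zeta|=1/\Lambda$ then gives $\|\partial_\zeta\Psi(0)\|\lesssim\Lambda$. This says that $\e\|\dot\sigma\|/\|\sigma\|\lesssim m+\e\ell$. Now \eqref{logD} becomes
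\[
\frac{2m-1}{\e}+\frac\ell4\leqslant C(m+\e\ell),
\]
which is false for small $\e$.
\end{proof}

\section{Construction of the Pulses}\label{pulse_sect}

\subsection{Pulses Near a Breather}

\begin{proof}[Proof of Proposition \ref{near_prop}]
Consider the solutions of \eqref{eq} on $y\leqslant0$ which are near $u^*$ in the norm $\sup e^{-3\e_*y/4}\|\bu\|$. They form a holomorphic family with parameters $\e$ and $\zeta$, where $\zeta$ has one component for each hyperbolic harmonic. This is the usual unstable manifold. For large $R$ one solves the variation of constants equation on $y\leqslant-R$ by contraction, prescribing the unstable components $\zeta$ at $-R$ and treating $(\e^2-\e_*^2)u$ as a source. One then applies the flow. The same argument for the linearized equation shows that differentiation in $\zeta$ at $u^*$ is an isomorphism onto the space of solutions $\psi$ in (b).

The map $\psi\mapsto\psi'(0)$ is injective on that space. Indeed, if $\psi'(0)=0$ then $\psi$ extends to a bounded solution which is even in $y$. By Lemma \ref{basic_lem} it is a multiple of the odd function $(u^*)'$, so it vanishes.

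Let $P$ be the orthogonal projection on the range of this map. The implicit function theorem solves $Pu'(0)=0$ for $\zeta=\zeta(\e)$. Let $B^\e$ be the even extension of the resulting solution. Then (b) holds. Two applications of variation of constants give \eqref{pulse}; for type I we use $\operatorname{Re}\sqrt\mu>2\operatorname{Re}\e$. In the situation of (a), Lemma \ref{tail_lem}(a) shows that $u^\e$ is close to $u^*$ in the weighted norm. Since $(u^\e)'(0)=0$, it equals $B^\e$.
\end{proof}

\subsection{A Quadratic Normal Form}

For small $\e$ the quadratic term of $f$ produces a potential whose $L^1$ norm is not small. We remove it by a linear transformation in the spirit of Shatah \cite{Sh}. Define
\[
\cN e^{in\theta}=\mu\alpha\Big(\frac{e^{i(n+1)\theta}}{2n+1}-\frac{e^{i(n-1)\theta}}{2n-1}\Big).
\]
This operator is bounded on $L^2$ and $H^1$, preserves even functions, and satisfies $[K^2,\cN]=2\mu\alpha\cos\theta$.

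\begin{lem}[Normal form]\label{nf_lem}
Let $|\e|$ be small, and let $|\e|\omega\leqslant\omega_1\leqslant\omega\lesssim1$ be weights depending on $y$. Suppose $v''+K^2v=Vv+g$, where
\[
V=2\mu\alpha\cA\cos\theta+\e^2q\,(2\alpha\varphi+3\beta\cos^2\theta)+O(|\e|^2\omega_1).
\]
Here $\cA$ and $q$ are functions of $y$ with $|\partial_y^i\cA|\lesssim|\e|^{1+i}\omega$ for $i\leqslant2$, and $\cA^2=\e^2(q+O(\omega_1))$. Then $\td v=(1+\cA\cN)^{-1}v$ and $\td g=(1+\cA\cN)^{-1}g$ satisfy
\begin{align}
(\partial_y^2+K^2)\td v^\perp&=\td g^\perp+O_{L^2}\big(|\e|^2\omega\|\td\bv\|\big),\label{nf1}\\
(\partial_y^2-\e^2+6\gamma\e^2q)\td v_1&=\td g_1+|\e|^2\,O\big(\omega_1|\td v_1|+\omega|\td v_1'|+\omega\|\td\bv^\perp\|\big).\label{nf2}
\end{align}
The errors are linear in $\td\bv$.
\end{lem}

\begin{proof}
Put $V_2=V-2\mu\alpha\cA\cos\theta$. The commutator identity gives
\[
(1+\cA\cN)(\td v''+K^2\td v)=g+\big(2\mu\alpha\cA^2\cos\theta\,\cN+V_2(1+\cA\cN)-\cA''\cN\big)\td v-2\cA'\cN\td v' .
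\]
All coefficients on the right are $O(|\e|^2\omega)$. Since $\cN\cos\theta=2\mu\varphi$, the coefficient of $\td v_1$ in the first harmonic is, up to $O(|\e|^2\omega_1)$,
\[
\e^2q\,\big((6\alpha\varphi+3\beta\cos^2\theta)\cos\theta\big)_1=\e^2q\big(-\tfrac52\alpha^2+\tfrac94\beta\big)=-6\gamma\e^2q .\qedhere
\]
\end{proof}

\subsection{Small Pulses}

\begin{proof}[Proof of Proposition \ref{small_prop}]
\step{1}{The formal solution}
Let $X=\e y$ and $s=\sech X$. Let $\mathcal P$ be the space of real polynomials in $se^{i\theta}$ and $se^{-i\theta}$ which are even in $\theta$ and have no constant term. It is preserved by $\partial_X^2$. For every $m\geqslant2$ we construct $u^{(m)}\in\e\mathcal P[\e]$ with
\[
\cE(u^{(m)})^\perp=O(\e^{m+1}s^2),\qquad \cE(u^{(m)})_1=O(\e^{m+2}s^3).
\]
The powers of $s$ are automatic, because the terms linear in $s$ cancel. Start with $u^{(2)}=\e Q\cos\theta+\e^2Q^2\varphi$. To pass from $m$ to $m+1$, add $\e^mp\cos\theta+\e^{m+1}h$ with $h=h^\perp$. The harmonics $n\neq1$ determine $h$ as $2Qp\,\varphi$ plus a known element of $\mathcal P$. By the computation in Lemma \ref{nf_lem}, the first harmonic then requires $(\partial_X^2-1+6s^2)p$ to equal a known odd polynomial in $s$ divisible by $s^3$. This has an odd polynomial solution, since
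\[
(\partial_X^2-1+6s^2)s^i=(i^2-1)s^i-(i+3)(i-2)s^{i+2}.
\]
For $m=2$ we can take $p=0$, by the symmetry $(\e,\theta)\mapsto(-\e,\theta+\pi)$ at fixed $X$.

\step{2}{Two linear problems}
We correct $u^{(m)}$ in two settings:
\begin{enumerate}
\item[(i)] $|\arg\e|<\pi/8$, for holomorphic functions of $y$ in the sector $\Omega=\{|\arg(-y)|\leqslant\pi/4\}$, continuous up to the boundary;
\item[(ii)] $-\pi/8<\arg\e<5\pi/8$, for functions on the ray $\Gamma=\{\arg(-y)=-\pi/4\}$.
\end{enumerate}
In both, $|\arg(-\e y)|\leqslant3\pi/8$. So $|s|\lesssim\omega:=|e^{\e y}|\leqslant e^{-c|\e y|}$. Take $\cA=\e Q$ and $q=Q^2$. We invert the operators on the left of \eqref{nf1} and \eqref{nf2}, on sources bounded by $\omega^2$ in $L^2(\mathbb{T})$, as follows.

For $n=1$, the operator $\partial_X^2-1+6s^2$ has an odd decaying solution and an even growing one. Use its Green function with Neumann condition at $0$, integrating along the ray through $y$. The result is $\e^{-2}(Ce^X+O(\omega^2))$ with $C$ bounded, and this may be differentiated once in $X$.

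For $n=0$ in (i), and for all $n\neq1$ in (ii), one sign of $\lambda_n$ satisfies $\operatorname{Re}(\lambda_ny)\leqslant-c(1+n)|y|$. Here too we use the Neumann Green function. For $n\geqslant2$ in (i), we use Duhamel's formula along the horizontal half line from $-\infty$ to $y$. Its kernel grows at a rate $O(|\e|^2)$, which is much less than $\operatorname{Re}\e$. So in both settings the harmonics $n\neq1$ of the result are $O(|\e|^{-1}\omega^2)$ in $\cH$.

\step{3}{The fixed point}
Write $B=u^{(m)}+v$ with $m\geqslant6$. Apply Lemma \ref{nf_lem} with $V=\mu f'(u^{(m)})$, $\omega_1=|\e|\omega$, and $g=\cE(u^{(m)})+O(v^2)$. Use the norm
\[
\|\td v\|_*=\sup\omega^{-1}\big(|\td v_1|+|\e|^{-1}|\td v_1'|\big)+|\e|^{-\frac12}\sup\omega^{-2}\|\td\bv^\perp\| .
\]
After inversion, the error terms in \eqref{nf1} and \eqref{nf2} have operator norm $O(|\e|^{1/2})$. The source contributes $O(|\e|^{m-1}+|\e|^{-2}\|\td v\|_*^2)$. So there is a unique fixed point with $\|\td v\|_*\leqslant|\e|^3$, and its norm is $O(|\e|^{m-1})$. The iterates are holomorphic in $\e$, and hence so is the limit.

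We define $B$ using $m=6$. By uniqueness, any larger $m$ gives the same $B$ once $|\e|$ is small enough. In setting (i) this proves \eqref{pulse}, with $b=2\gamma^{-1/2}\e(1+O(\e))$. It also proves \eqref{small_pulse}, because $\sigma=(1+\cA(0)\cN)\td v'(0)$ and $\td v'(0)$ has only harmonics $n\geqslant2$.

Suppose from now on that $\sigma\equiv0$. Then the restriction to $\Gamma$ of the solution from (i) satisfies all the Neumann conditions, so it is the solution from (ii). Thus $B|_\Gamma$ and $b$ extend holomorphically to $-\pi/8<\arg\e<5\pi/8$, with $B$ bounded and $b\neq0$.

\step{4}{Expansion at infinity}
Let $\Delta$ be a small closed disc in $\{|\e|<\e_1,\ 0<\arg\e<\pi/8\}$. For $\e\in\Delta$ we seek a solution of \eqref{eq} as a power series $\mathcal F(z,w,\chi)=z+w+\chi+\cdots$ in
\[
z=\tfrac b2e^{\e y+i\theta},\qquad w=\tfrac b2e^{\e y-i\theta},\qquad\chi=\varkappa e^{\sqrt\mu y}.
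\]
The divisor for $z^jw^k\chi^l$ is $((j+k)\e+l\sqrt\mu)^2-\lambda_{j-k}^2$. The numbers $\e$ and $\sqrt\mu$ are linearly independent over $\R$ and have arguments less than $\pi/8$ in size. For $|n|\geqslant2$, $\lambda_n$ is nearly imaginary. Hence the divisors with $j+k+l\geqslant2$ are bounded away from zero. By contraction in the algebra of absolutely convergent series, $\mathcal F$ converges near the origin, uniformly on $\Delta$. For $l=0$ the divisor is $\mu L_{jk}$ with $\nu=4\e^2/\mu$, so $\mathcal F(z,w,0)=F(z,w)$.

The proof of Lemma \ref{tail_lem}(b) applies uniformly on $\Delta$, since $\operatorname{Re}\lambda_n=O(|\e|^2)$ for $n\geqslant2$. The difference $B-F(z,w)$ has no $e^{\e y}$ term, so it equals $e^{\sqrt\mu y}(\varkappa+o(1))$ with $\varkappa$ bounded. With this choice of $\varkappa$, the same lemma gives $B=\mathcal F(z,w,\chi)$ for $y$ near $-\infty$. By analytic continuation this holds for all large $y\in\Omega$, and in particular on $\Gamma$.

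\step{5}{Continuation of the coefficients}
Fix $j,k$ and a point $\e'\in i(0,\e_1)$. Choose connected open sets
\[
\Delta\cup\{\e'\}\subset\mathcal D'\Subset\mathcal D\Subset\{0<|\e|<\e_1,\ 0<\arg\e<5\pi/8\}.
\]
Let $\lambda=(j+k)\e$. For a large integer $m$, let $\lambda'$ range over the other numbers $n\e+l\sqrt\mu$ with $n,l\geqslant0$ and $n+l\leqslant m$. They differ from $\lambda$ on $\overline{\mathcal D}$, because $\e/\sqrt\mu$ is not real there. Choose $h\in\Gamma$ so small that $e^{\lambda h}\neq e^{\lambda'h}$ on $\overline{\mathcal D}$, and let $\mathsf T$ be translation in $y$ by $h$. For $t\in\mathbb{N}$ define the holomorphic functions
\[
x_t(\e)=e^{-\lambda th}\Big(\prod_{\lambda'}\frac{\mathsf T-e^{\lambda'h}}{e^{\lambda h}-e^{\lambda'h}}\av{Be^{-i(j-k)\theta}}\Big)(th).
\]
The product annihilates each $e^{\lambda'y}$ and fixes $e^{\lambda y}$. So, with $c,C>0$ independent of $m$,
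\[
x_t=O_m(e^{Ct|h|})\ \text{ on }\mathcal D,\qquad x_t=(b/2)^{j+k}c_{jk}(\nu)+O_m(e^{(C-cm)t|h|})\ \text{ on }\Delta .
\]
By the two constants theorem, $x_{t+1}-x_t=O_m(e^{(C-c'm)t|h|})$ on $\mathcal D'$, with $c'>0$ independent of $m$. For large $m$ the $x_t$ therefore converge uniformly on $\mathcal D'$. The limit is holomorphic and agrees with $(b/2)^{j+k}c_{jk}(\nu)$ on $\Delta$. Hence $c_{jk}$ has no pole at $\nu(\e')$. As $\e'$ varies, $\nu(\e')$ covers an interval $(-r,0)$ which does not depend on $j,k$. So $f$ is not resonant.
\end{proof}

\section{Chains of Pulses}\label{chain_sect}

We now prove Propositions \ref{end_prop} and \ref{action_prop}. Write $u=u^\e$ and $B^{[j]}=B(\cdot-y_j)$. Let $d(y)=\min_j|y-y_j|$, and let $\bar y_j$ be the midpoint of $[y_j,y_{j+1}]$. If $N=1$, all terms containing $\tau$ are read as zero.

We first record some facts that hold for any choice of the $y_j$ with $\e\ell\to\infty$. With $V=\mu\int_0^1f'(U+sv)\,ds$, the remainder solves
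\begin{equation}\label{v_eq}
v''+K^2v=Vv+\cE(U),\qquad \cE(U)=2\sigma\sum_j\delta_{y=y_j}+I,\qquad I=\mu\Big(f(U)-\sum_jf(B^{[j]})\Big).
\end{equation}
Each term of $I$ contains a product of two different pulses, and $\cos^2\theta$ has no first harmonic. So \eqref{pulse} gives
\begin{equation}\label{I_est}
\int\big(\e\|I\|+\|I'\|+|I_1|\big)dy\lesssim\e^3\ell\tau^2 .
\end{equation}
We also have
\begin{equation}\label{gap}
\e^2\tau\lesssim\sup_y\tn{v}.
\end{equation}
Indeed, suppose the right side is $o(\e^2\tau)$ along a sequence. At the midpoint of a shortest gap, \eqref{pulse} gives $A=(2+o(1))b\tau$ and $|A'|+\|\bu^\perp\|=o(\e^2\tau)$. This contradicts the inequality $\e^2A^2\lesssim A'^2+\|\bu^\perp\|^2+A^4$, which follows from \eqref{pressure}.

In both cases below we prove the first two relations in \eqref{chain}, together with $\|\bu\|\lesssim\e e^{-\e d/2}$. The third relation then follows on splitting the integral at $d=4\ell$ and using \eqref{negl}.

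\subsection{Proof of Proposition \ref{end_prop} when $\e_*>0$}\ 

\step{1}{Decomposition}
By \eqref{Sdot} and \eqref{basic}, $\|\bu\|$ and $\int\|\bu\|^4$ stay bounded. Also $\|\bu\|$ changes by a bounded factor on unit intervals. So the set $\{\|\bu\|\geqslant\eta\}$, which is nonempty by Lemma \ref{tail_lem}(a), is covered by a bounded number of unit intervals. Given any sequence $\e\downarrow\e_*$, pass to a subsequence along which this set lies within bounded distance of $N$ of its points $y_1<\dots<y_N$, with $\ell\to\infty$. By Lemma \ref{tail_lem}(a),
\begin{equation}\label{loc}
\|\bu\|\lesssim e^{-\e d}.
\end{equation}
Apply Duhamel's formula from $\bar y_{j-1}$, or from $-\infty$ if $j=1$. It writes the oscillatory part of $\bu(y_j)$ as $o(1)$ plus a term bounded in $H^2\times H^1$. So along a further subsequence $\bu(\cdot+y_j)$ converges in $\cH$, locally uniformly. The limit is an admissible breather, even in $\theta$, with $A\geqslant0$. Hence $u^*=u^{\e_*}$ exists, and after shifting the $y_j$ we have $\bu-\sum\bu^*(\cdot-y_j)\to0$ uniformly.

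The monotone function $S$ then tends to $N\cS(u^*)$. So $N$ does not depend on the sequence, and the decomposition holds as $\e\downarrow\e_*$. If $N=1$, evenness forces $y_1\to0$, and Proposition \ref{near_prop}(a) gives $\sigma\equiv0$.

Let $N\geqslant2$. Fix $s_0<0$ with $(u_1^*)'(s_0)\neq0$. By the intermediate value theorem we can move each $y_j$ by $o(1)$ so that $A(y_j+s_0)=B_1(s_0)$. Then $v_1(y_j+s_0)=O(\tau^2)$.

\step{2}{The upper bound}
We claim that $\sup\|\bv\|\lesssim\|\sigma\|+\ell\tau^2$. If this fails along a sequence, put $\psi=v/\sup\|\bv\|$. By \eqref{v_eq} and \eqref{loc},
\begin{equation}\label{psi}
\|(\psi,\psi')(y)\|\lesssim\int\big(\mathbf 1_{s<y}+e^{-\e|y-s|}\big)e^{-\e d(s)}\|\psi(s)\|\,ds+o(1).
\end{equation}
Along a subsequence, each $\psi(\cdot+y_j)$ converges locally uniformly in $L^2(\mathbb{T})$. The limit $\psi^{[j]}$ is a bounded solution of the equation linearized at $u^*$, and its first harmonic vanishes at $s_0$. Suppose $\psi^{[i]}=0$ for all $i<j$. Then \eqref{psi} shows that $\psi^{[j]}$ decays exponentially at $-\infty$, so it vanishes by Lemma \ref{basic_lem}. By induction all the limits vanish. The right side of \eqref{psi} then tends to zero uniformly, which is absurd.

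Since $\ell\tau\to0$, the claim and \eqref{gap} give $\tau\lesssim\|\sigma\|$ and $\sup\|\bv\|\lesssim\|\sigma\|$.

\step{3}{The lower bound}
By analyticity, $\sigma/\|\sigma\|$ converges to a unit vector $\hat\sigma$. Suppose $\tau=o(\|\sigma\|)$ along a sequence. A subsequence of $v(\cdot+y_1)/\|\sigma\|$ converges to a function $\psi$ which solves the linearized equation for $y\neq0$, and whose derivative jumps by $2\hat\sigma$ at $0$. As before, $\psi$ decays exponentially at $-\infty$. By \eqref{loc}, $\|\bv(\bar y_1)\|\lesssim\tau=o(\|\sigma\|)$. Integrating the oscillatory part backwards from $\bar y_1$, we see that $\psi$ decays exponentially at $+\infty$ as well. The even part of $\psi$ is then a decaying solution on $y\leqslant0$ with derivative $-\hat\sigma$ at $0$. This contradicts Proposition \ref{near_prop}(b). So $\|\sigma\|\lesssim\tau$.\qed

\subsection{Proof of Proposition \ref{end_prop} when $\e_*=0$}\ 

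\step{1}{Decomposition}
By \eqref{basic}, the breathers are of type I once $\e$ is small. By \eqref{small3} and \eqref{Sdot}, $\e\dot S\geqslant(3-C\e)S$. Integrating, we get $S\lesssim\e^3$, and so $M\lesssim\e$. By \eqref{small2}, the positive function $a(X)=\e^{-1}A(X/\e)$ satisfies
\[
a_{XX}=a-2\gamma a^3+O(\e a),\qquad a_X^2=a^2-\gamma a^4+O(\e),\qquad\int a^2dX\lesssim1 .
\]
At a local maximum the first two relations force $a=\gamma^{-1/2}+o(1)$. So the translate of $a$ centered there converges locally to $Q$ in $C^2$. The local maxima $X_j$ are therefore far apart and bounded in number. Outside large fixed neighborhoods of them $a$ is small, so $a_{XX}\geqslant a/4$. The maximum principle gives $a\lesssim\sum e^{-|X-X_j|/2}$. Thus $a-\sum Q(\cdot-X_j)\to0$ uniformly and in $L^2$. As $M$ is continuous in $\e$, the number $N$ of maxima is eventually constant.

Let $s_0=-1/\e$. Choose $y_j$ with $\e y_j-X_j\to0$ and $A(y_j+s_0)=B_1(s_0)$. Then $v_1(y_j+s_0)=O(\e\tau^2)$, and $\|\bu\|\lesssim\e e^{-\e d/2}$.

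\step{2}{The upper bound}
Write $Q^{[j]}=Q(\e(y-y_j))$. By \eqref{small1}, \eqref{small2} and \eqref{small_pulse}, Lemma \ref{nf_lem} applies to \eqref{v_eq} with
\[
\cA=\tfrac12\Big(A+\e\sum Q^{[j]}\Big),\qquad q=\sum(Q^{[j]})^2,\qquad\omega=e^{-\e d/2},
\]
and with a weight $\omega_1\leqslant\omega$ which tends to zero uniformly. In particular $\int\omega_1dy=o(\e^{-1})$. Put
\[
E_1=\sup\big(|\td v_1|+\e^{-1}|\td v_1'|\big),\qquad E_\perp=\sup\|\td\bv^\perp\| .
\]
Solve \eqref{nf1} by integration from $-\infty$ for $n\geqslant2$, and with the decaying Green function for $n=0$. Integrate by parts once in the contribution of $I^\perp$, and note that $\td I-I=O_{L^2}(\e\|I\|)$. By \eqref{I_est},
\begin{equation}\label{Eperp}
E_\perp\lesssim\|\sigma\|+\e^3\ell\tau^2+\e(E_1+E_\perp).
\end{equation}

For \eqref{nf2} we use the following estimate. If the $\e y_j$ are far apart, then bounded solutions of $p_{XX}-p+6\gamma qp=g$, with $g$ a finite measure, satisfy
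\[
\|p\|_{W^{1,\infty}}\lesssim\int|g|\,dX+\sum_j|p(\e y_j-1)| .
\]
Otherwise there would be a normalized sequence whose limit near each $\e y_j$ is a bounded solution of $p_{XX}-p+6\sech^2(X)p=0$ vanishing at $-1$. Such a solution is a multiple of $Q_X$, and hence zero. Convolution with $e^{-|X|}$ then gives a contradiction.

By \eqref{small_pulse}, the point masses in $\td g_1$ are $O(\e\|\sigma\|)$. So the estimate gives
\begin{equation}\label{E1}
E_1\lesssim\|\sigma\|+\e^2\ell\tau^2+o(E_1)+E_\perp .
\end{equation}
Together, \eqref{Eperp} and \eqref{E1} imply $\sup\tn v\lesssim\e E_1+E_\perp\lesssim\|\sigma\|+\e^3\ell\tau^2$. Since $\e\ell\tau\to0$, \eqref{gap} gives $\e^2\tau\lesssim\|\sigma\|$. So $\tau$ vanishes to infinite order in $\e$, and $\ell\tau\to0$. Returning to \eqref{Eperp} and \eqref{E1}, we get $\sup\|\bv\|\lesssim E_1+E_\perp\lesssim\|\sigma\|$.

\step{3}{The lower bound}
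Let $y_1<y<y_2$, with $y_2=\infty$ if $N=1$. The proof of \eqref{Eperp} shows that the harmonics $n\geqslant2$ of $\td\bv(y)$ equal the free wave generated by $2\Pi\sigma\,\delta_{y=y_1}$, up to $o(\|\sigma\|)$. This wave has norm $\approx\|\sigma\|$ for every such $y$. Hence $\|\sigma\|\lesssim\|\bv^\perp(y)\|$.

If $N=1$, let $y\to\infty$. We get $\sigma=0$ for all small real $\e$, so $\sigma\equiv0$. If $N\geqslant2$, take $y=\bar y_1$. By \eqref{small1} and \eqref{pulse},
\[
\|\sigma\|\lesssim\e A(\bar y_1)+\e^2\tau^2\lesssim\e^2\tau+\e\|\sigma\| .
\]
So $\|\sigma\|\lesssim\e^2\tau$.\qed

\subsection{Estimates for the Action}

\begin{proof}[Proof of Proposition \ref{action_prop}]
Fix a real $\e$ and freeze the points $y_j$. Then $U$, $I$, $H$ and $\Phi=\cS(U)-N\cS(B)$ are holomorphic functions of the parameter.

\step{1}{The superposition}
Divide the line at the midpoints into intervals $J_j\ni y_j$. On $J_j$ put $R=U-B^{[j]}$, and let $\cS_j$ be the action restricted to $J_j$. We have $W(B+R)=W(B)+W'(B)R+W(R)+O(|B||R|^2)$. So an integration by parts gives
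\[
\cS_j(U)=\cS_j(B^{[j]})+\cS_j(R)+\av{(B^{[j]})'R}\Big|_{\partial J_j}+2\av{\sigma R(y_j)}+O\Big(\int_{J_j}\av{|B^{[j]}||R|^2}\Big).
\]
By \eqref{pulse} and \eqref{negl}, the last integral is $O(\tau^3)$, and so is $\cS_j(R)-\sum_{i\neq j}\cS_j(B^{[i]})$. Each of the two boundary terms at $\bar y_j$ equals $-\frac12\e b^2e^{-\e\ell_j}+O(\tau^3)$. Summing over $j$,
\begin{equation}\label{Phi}
\Phi=-H+O(\tau^3+\|\sigma\|\tau^2).
\end{equation}
This estimate and \eqref{I_est} also hold on the complex disc of radius $1/\ell$ about $\e$. On that disc $\tau+\|\sigma\|\lesssim\e^4$. Cauchy's estimate gives, at the center,
\begin{equation}\label{Phidot}
\dot\Phi=-\dot H+O(\ell\e^4\tau^2),\qquad\int\|\dot I\|\,dy\lesssim\e^2\ell^2\tau^2 .
\end{equation}
On a disc of radius comparable to $\e$ it gives $\|\dot U\|_{L^\infty}\lesssim1$.

\step{2}{Proof of \eqref{D1}}
Apply the trapezoid rule to $\frac{d}{ds}\cS(U+sv)$, and use $\cE(u)=0$. This gives
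\[
\cS(u)=\cS(U)+\tfrac12(\cE(U),v)+O\Big(\int\av{|v|^3}\Big).
\]
Insert \eqref{v_eq} and \eqref{Phi}. By \eqref{chain} and \eqref{I_est} all the errors are $O(\ell\tau^3)$. By \eqref{negl} this is $o(\|\sigma\|^2)$.

\step{3}{Proof of \eqref{D2}}
By \eqref{Sdot},
\[
\dot D=\dot\Phi+2\e\int\av{W(u)-W(U)}\,dy-(\cE(U),\dot U).
\]
Let $\mathcal L$ be the linearization of $\cE$ at $U$, which is symmetric. Then $-\cE(U)=\mathcal Lv+O(v^2)$ and $\partial_\e(\cE(U))=\mathcal L\dot U+2\e W'(U)$. Therefore
\[
\dot D=\dot\Phi+\big(\partial_\e(\cE(U)),v\big)+O\Big(\int\|v\|^2\Big)=\dot\Phi+2\sum_j\av{\dot\sigma\,v(y_j)}+(\dot I,v)+O(\ell\|\sigma\|^2).
\]
Now use \eqref{Phidot}, \eqref{chain} and \eqref{negl}.
\end{proof}

\section{The Resonances}\label{res_sect}

\begin{proof}[Proof of Theorem \ref{thm_res}]
Rescaling $u$ by a nonzero complex constant multiplies each $c_{jk}$ by a nonzero constant. So we may replace $-u^3$ by $8u^3$. Let $\vartheta=w\partial_w$. The series $Y(w)=F(0,w)$ solves $\vartheta^2Y=Y+f(Y)$, and therefore
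\[
Y=\frac w{1-w}\ \text{ if }f=3u^2+2u^3,\qquad Y=\frac w{1-w^2}\ \text{ if }f=8u^3 .
\]
In both cases $Y$ has integer coefficients, and $F(z,0)=Y(z)$.

\step{1}{Choice of the pole}
Fix an even integer $m\geqslant4$. By Dirichlet's theorem there is a prime $p>2m^2$ with $p\equiv m+1\pmod{2m}$. Set
\[
n=\frac{p-1}m,\qquad k_0=p-n,\qquad\nu_0=-\frac{n^2-1}{pk_0}.
\]
Then $n>m$ is odd, $k_0$ is even, and $L_{pk_0}(\nu_0)=0$. Also $-1/(m^2-m)<\nu_0<0$. It suffices to prove that $c_{pk_0}$ has a pole at $\nu_0$. From now on $\nu=\nu_0$, and congruences are modulo $p$ in the ring $\mathbb{Z}_{(p)}$ of rationals with denominator prime to $p$. We have $k_0\equiv1/m$ and $p\nu_0\equiv m-1/m\not\equiv0$.

\step{2}{Reduction modulo $p$}
If $0<j<p$ and $0<k\leqslant k_0$, then $L_{jk}$ has $p$-adic valuation $-1$. In the row $j=p$,
\[
L_{pk}\equiv k^2+(m-1/m)k-1=(k+m)(k-1/m).
\]
This is a unit for $0<k<k_0$, because $p-m>k_0$. By induction in \eqref{recursion}, every $c_{jk}$ with $j\leqslant p$, $k\leqslant k_0$ and $(j,k)\neq(p,k_0)$ is finite at $\nu_0$ and lies in $\mathbb{Z}_{(p)}$. Those with $0<j<p$ and $k>0$ are divisible by $p$.

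The coefficient $c_{pk_0}$ does not enter $f(F)$ modulo $(z^{p+1},w^{k_0+1})$. So for computing $f(F)$ modulo $(p,z^{p+1},w^{k_0+1})$ we may replace $F$ by
\[
Y(z)+Y(w)+z^p\Psi(w),\qquad\Psi=\sum_{0<k<k_0}c_{pk}w^k .
\]
Suppose that $c_{pk_0}$ has no pole at $\nu_0$. Then $[z^pw^{k_0}]f(F)=0$, and row $p$ of \eqref{recursion} becomes
\begin{equation}\label{modp}
\mathsf L\Psi\equiv G\pmod{p,\ w^{k_0+1}},\qquad \mathsf L=\vartheta^2+(m-1/m)\vartheta-1-f'(Y).
\end{equation}
Here $G=[z^p]\big(f(Y(z)+Y(w))-f(Y(z))\big)$. For $f=3u^2+2u^3$ we find $G=6pY+6Y^2\equiv6Y^2$. For $f=8u^3$ we find $G=24Y^2$.

\step{3}{The solvability condition}
For any series $P$ we have $[w^{k_0}](P\,\vartheta\Psi)=[w^{k_0}](\Psi\,(k_0-\vartheta)P)$. So the adjoint of $\mathsf L$ for the pairing $[w^{k_0}](P\Psi)$ is congruent to
\[
\mathsf L^*=\vartheta^2-2\xi\vartheta-f'(Y),\qquad\xi=\tfrac12(m+1/m).
\]
If $P\in\mathbb{Z}_{(p)}[[w]]$ and $\mathsf L^*P=0$, then \eqref{modp} implies $[w^{k_0}](PG)\equiv0$. We show that this fails. Put
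\[
P_\xi(x)=6x^2+6(1-\xi)x+(1-\xi)(1-2\xi).
\]

For $f=3u^2+2u^3$ we have $\vartheta Y=Y+Y^2$ and $f'(Y)=6(Y+Y^2)$. Substitution shows that $P=P_\xi(Y)$ solves $\mathsf L^*P=0$. Since $[w^k]Y^i=\binom{k-1}{i-1}$,
\[
[w^{k_0}](PG)\equiv6(k_0-1)(k_0-1-\xi)(k_0-1-2\xi)\equiv-\frac{3(m^2-1)(m^2+2m-1)}{m^2}.
\]
This is nonzero because $p>2m^2$.

For $f=8u^3$, let $Z=w^2/(1-w^2)$. Then $\vartheta Z=2(Z+Z^2)$ and $f'(Y)=G=24(Z+Z^2)$. So $P=P_{\xi/2}(Z)$ solves $\mathsf L^*P=0$, and $PG=(\vartheta^2-2\xi\vartheta)P$. Since $k_0^2-2\xi k_0\equiv-1$,
\[
[w^{k_0}](PG)\equiv-[w^{k_0}]P=-3(k_0-\xi)\equiv\tfrac32(m-1/m)\not\equiv0 .
\]
In both cases $c_{pk_0}$ has a pole at $\nu_0$. Letting $m\to\infty$ proves resonance.

\step{4}{Generic polynomials}
The divisors used in Step 2 are nonzero and do not depend on $f$. So at $\nu_0$, the number $[z^pw^{k_0}]f(F)$ is a polynomial over $\mathbb{Q}$ in the Taylor coefficients of $f$. By Step 3 it does not vanish at $f=8u^3$, which belongs to both families in the statement. It therefore does not vanish when the coefficients are algebraically independent.
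\end{proof}

\end{document}
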